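\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Simple Kazhdan groups of volume preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We construct infinite simple groups with Kazhdan's property (T) which act ergodically on closed manifolds by volume preserving $C^\infty$ diffeomorphisms. Thus a Kazhdan group may have such an action without having any nontrivial finite quotient or linear representation.

\medskip

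\noindent{\bf Subject classification AMS (2020)}: primary 22D55, 37C85; secondary 20E32, 57S05.

\section*{Introduction}

The guiding idea of Zimmer's program is that a rigid group can act on a closed manifold, preserving a volume, only as far as its linear representations allow (see \cite{Fi}). Several theorems support this idea when rigidity just means property (T). In the following ones, $\Gamma$ is a discrete Kazhdan group acting by smooth volume preserving diffeomorphisms on a closed connected manifold $M$ of positive dimension.

\smallskip

\noindent (a) If the action preserves a measurable Riemannian metric, then it has discrete spectrum \cite{Zi}. H.~Lee and N.~Miller recently proved that it even preserves a smooth metric, and they deduced that every action as above on a surface has finite image \cite{LM}.

\noindent (b) If $\Gamma$ has no nontrivial finite quotient and satisfies the fixed point property for nonpositively curved Hilbert manifolds, then the action is trivial \cite{FS}.

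\noindent (c) If $\Gamma$ is a product of at least two groups, one of which has only finitely many finite quotients, then the action is not ergodically irreducible \cite[Corollary 1.4]{FM}.

\smallskip

Furthermore, in all the actions with infinite image that we know (isometric actions, affine actions and their modifications, actions of $\mathrm{Aut}(F_n)$ on products of compact groups), the group has an infinite linear quotient. This leaves open whether that is always so, and in particular whether (b) holds with property (T) in place of the stronger fixed point property. We answer both questions in the negative.

\medskip

\noindent{\bf Theorem A.} {\em There is a closed connected manifold $X$ of dimension $17$, endowed with a volume form, such that for every large enough $n$ the group of volume preserving $C^\infty$ diffeomorphisms of $X^n$ contains an infinite, finitely generated, simple subgroup $\Gamma_n$ with property (T). The elements of $\Gamma_n$ are isotopic to the identity, and its action is minimal and ergodic.}

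\medskip

Finitely generated linear groups are residually finite, so $\Gamma_n$ has no nontrivial finite dimensional representation over any field. Hence the hypothesis of (a) cannot be replaced by the absence of linear representations, and (c) has no analogue for a single factor.

The group $\Gamma_n$ is generated by skew products, each of which moves one factor of $X^n$ according to the position in another one. To prove property (T) we let $n$ tend to infinity and take a limit of harmonic cocycles. This method is due to M.~Nitsche \cite{Ni}; it was extended by R.~Sauer and E.~Schesler \cite{SS}, and the underlying decomposition of the Laplacian appears in \cite{KKN}. It reduces the problem to the following description of the cocycles of the union $\Gamma$ of the groups $\Gamma_n$. Here $\fS$ is the group of finitely supported permutations of the factors; the remaining terms are defined in \S 3.1.

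\medskip

\noindent{\bf Theorem B.} {\em Let $b$ be a cocycle of $\Gamma\rtimes\fS$ with values in a tame orthogonal representation. If $b$ vanishes on $\fS$, then there are vectors $\xi_i\in H_{\{i\}}$, permuted by $\fS$ like their indices, such that $b(g)=\sum_i(\xi_i-g\xi_i)$ for all $g\in\Gamma$.}

\medskip

For the proof we turn the cocycle into a measure, a priori infinite, on the space of subalgebras of a countable algebra of smooth functions. We show that a typical subalgebra which is large enough can miss functions at one point only. The distribution of this point is then ruled out by two computations of area in the plane. One rests on the identity $e^{-1/s}=(e^{-1/(2s)})^2$, and the other on the factorisation of $s^2-t$.

The article is organised as follows. The results from the literature that we need are stated in \S 1. In \S 2 we construct the groups and prove that they are simple. In \S 3 we prove both theorems, assuming a statement about measures on subalgebras (Proposition \ref{key}). That statement is the heart of the matter, and \S 4 is devoted to it.

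\medskip

\noindent{\bf Remark.} The argument gives no explicit value of $n$. It uses flat functions, and so it says nothing about real analytic actions.

\section{Some tools}

\subsection{Property (T) and harmonic cocycles}

Our Hilbert spaces are real, and we write $gv$ for the image of a vector under an orthogonal representation. A {\em cocycle} is a map satisfying $b(gh)=b(g)+gb(h)$. A countable group has property (T) if and only if all its cocycles are bounded. If $\|b\|\le C$, then $b(g)=(1-g)v$ for a unique $v$ orthogonal to the invariant vectors, and $\|v\|\le C$ (see \cite{BHV}). When $g$ and $h$ commute,
\begin{equation}\label{comm}
(1-h)b(g)=(1-g)b(h).
\end{equation}

\noindent{\bf Theorem \cite{Mo,KS,Sh}.} {\em Let $S$ be a finite symmetric generating family of a group, repetitions being allowed. If the group does not have property (T), then it has a nonzero cocycle such that $\sum_{g\in S}b(g)=0$.}

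\subsection{Elementary groups}

For a commutative unital ring $Q$, let $G(Q)$ be the group generated by the $6\times6$ elementary matrices $E_{pq}(f)$, where $f\in Q$, $1\le p\le3$, $1\le q\le 6$ and $p\ne q$. Thus $G(Q)=\mathrm{EL}_3(Q)\ltimes M_3(Q)$. With the convention $[a,c]=aca^{-1}c^{-1}$, one has
\begin{equation}\label{stein}
[E_{pp'}(f),E_{p'q}(f')]=E_{pq}(ff'),\qquad p'\in\{1,2,3\}\setminus\{p,q\}.
\end{equation}
Hence $G(Q)$ is perfect. Moreover, if $Q$ is generated by a family of unital subrings $Q_j$, then $G(Q)$ is generated by the $G(Q_j)$.

\medskip

\noindent{\bf Theorem \cite{EJ,Ka}.} {\em If the ring $Q$ is finitely generated, then $\mathrm{EL}_3(Q)$ and the pair $(\mathrm{EL}_2(Q)\ltimes Q^2,Q^2)$ have property (T). For any $Q$, the set of all elementary matrices is a Kazhdan set of $\mathrm{EL}_3(Q)$, with a constant $\varepsilon_0>0$ independent of $Q$.}

\medskip

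The first assertion implies that $G(Q)$ is a Kazhdan group when $Q$ is finitely generated. We use the second one as follows.

\begin{lem}\label{unif}
There is a universal constant $C_0$ such that every cocycle of $G(Q)$ satisfies $\sup\|b\|\le C_0\sup_{p,q,f}\|b(E_{pq}(f))\|$.
\end{lem}

\begin{proof}
Suppose that the last supremum is $1$, and let $r=\varepsilon_0^2/8$. By Schoenberg's theorem, $e^{-r\|b(g)\|^2}=\langle gv,v\rangle$ for a unit vector $v$ of some representation. Elementary matrices move $v$ by at most $\sqrt{2r}$, so the elements of $\mathrm{EL}_3(Q)$ move it by at most $2\sqrt{2r}/\varepsilon_0=1$. Thus $r\|b\|^2\le\log 2$ on $\mathrm{EL}_3(Q)$. Each element of $M_3(Q)$ is a product of nine elementary matrices.
\end{proof}

\section{Construction of the groups}

\subsection{The homogeneous space}

Let $G=G(\R)=\mathrm{SL}_3(\R)\ltimes M_3(\R)$. Take an order $\mathfrak o\subset M_3(\R)$ in a central division algebra of degree $3$ over $\mathbb Q$. Its elements of determinant one form a cocompact lattice $\mathfrak o^1$ of $\mathrm{SL}_3(\R)$ (see \cite{WM}). So $\Lambda=\mathfrak o^1\ltimes\mathfrak o$ is a cocompact lattice of $G$, and
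$$X=G/\Lambda$$
is a closed connected manifold with a $G$-invariant volume form. Let $\cO\subset\R$ be the ring generated by $1/6$ and the entries of the elements of $\mathfrak o$. It is finitely generated, and $G(\cO)$ is dense in $G$. {\em All algebras below are unital $\cO$-algebras, and all polynomials have coefficients in $\cO$.} We write $Q\vee Q'$ for the algebra generated by $Q$ and $Q'$.

A {\em coordinate} is a function $u$ on $G$ which is a polynomial of degree one in the entries, and for which there is $v\in M_3(\cO)$ such that
$$u(\tau_u(t)g)=u(g)+t,\qquad\text{where }\ \tau_u(t)=\begin{pmatrix}I&tv\\0&I\end{pmatrix}.$$
If $u$ is a coordinate, then so are $au+c$ and $u(\gamma\,\cdot)$ for $a\in\cO^\times$, $c\in\cO$ and $\gamma\in G(\cO)$. Our standard coordinate is $s=g_{14}$, with $\tau(t)=E_{14}(t)$. The flow $\tau$ acts freely on $X$. Indeed, for $t\neq0$ the conjugates of $\tau(t)$ are translations by matrices of rank one, and $\mathfrak o$ contains no such matrix. A {\em local coordinate} on $X$ is the composition of a coordinate with a local section of $G\to X$.

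\subsection{An algebra of smooth functions}

Define smooth functions on $\R$ by letting $\theta(t)=\kappa(t)=0$ for $t\le0$, and
$$\theta(t)=e^{-1/t},\qquad \kappa(t)=\exp\big(-\theta(1-t)/t\big)\qquad\text{for }t>0.$$
Note that $\kappa=1$ on $[1,\infty)$. Put $\omega(t)=\kappa(5+t)\kappa(5-t)$ and $\omega_+(t)=\omega(t)\kappa(6t-1)$. These functions are supported in $[-5,5]$, and they equal $1$ on $[-4,4]$ and $[1/3,4]$ respectively. Let
$$\cB=\{\ \omega,\ \ \omega\,\theta,\ \ \omega\, e^{t},\ \ \omega\, e^{-t},\ \ \omega_+\sqrt t,\ \ \omega_+/t\ \}.$$

Denote by $u_1,\dots,u_{16}$ the functions $g_{24}$ and $g_{pq}-\delta_{pq}+g_{24}$, where $p\le 3$ and $(p,q)\ne(1,4),(2,4),(3,3)$. They are $\tau$-invariant coordinates. For large $m$, the function $\chi=\prod_j\omega(2^mu_j)$ is supported in a thin tube around $\tau(\R)$, and the part $|s|\le7$ of this tube injects into $X$. We may therefore regard
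\begin{equation}\label{gens}
\hat F=F(s)\chi\quad(F\in\cB),\qquad \omega(s)\chi\, g_{pq},\qquad \omega(2^ms)\chi
\end{equation}
as smooth functions on $X$. Let $V$ be an open neighbourhood of the identity in $\{s=0\}$ on which $\chi=1$. Then
\begin{equation}\label{tube}
\hat F(\tau(t)z\Lambda)=F(t)\qquad\text{for } |t|<6,\ z\in V.
\end{equation}
We put $O=\tau((-1,1))V\Lambda$, an open subset of $X$. Let $R_*$ be the algebra generated by the $G(\cO)$-translates of the functions (\ref{gens}).

\begin{lem}\label{alg}
If $m$ is large enough, the following hold.

\noindent {\rm (i)} For every point of $X$ and every neighbourhood of it, $R_*$ contains a function with values in $[0,1]$ which equals $1$ near the point and is supported in the neighbourhood.

\noindent {\rm (ii)} The entries of any local section of $G\to X$ agree locally with elements of $R_*$.

\noindent {\rm (iii)} Each element of $R_*$ is locally a polynomial in entries of local sections and in functions $F(u)$, where $F\in\cB$ and $u$ is a local coordinate.
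\end{lem}

\begin{proof}
Assertion (iii) is clear. Assertion (ii) holds for one section over $O$. The others are locally obtained from it by using $G(\cO)$ on the left and $\Lambda$ on the right.

For (i), fix a finite symmetric generating set of $\Lambda$ containing the identity. Choose a ball $\mathfrak b$ around $0$ in the Lie algebra such that $Y\mapsto\exp(Y)\Lambda$ is injective on the union of the images of $\mathfrak b$ under these generators. Suppose that $Y\in\mathfrak b$ and that the $\Lambda$-orbit of $\exp(Y)\Lambda$ stays in $\exp(\mathfrak b)\Lambda$. By induction on word length, $\mathrm{Ad}(\Lambda)Y\subset\mathfrak b$. So $\mathrm{Ad}(G)Y$ is bounded, and $Y$ is fixed by each unipotent group $E_{pq}(\R)$. Thus $Y$ is central, that is, $Y=0$.

For large $m$, the last function in (\ref{gens}) is supported in $\exp(\mathfrak b)\Lambda$. By what we have just seen, given $x\ne y$ in $X$, some $G$-translate of it equals $1$ near $x$ and $0$ near $y$. By density, the same holds for some $G(\cO)$-translate. Finite products of such translates give (i).
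\end{proof}

If the sets $\{\rho_i=1\}$ cover a space, then the functions $\rho_i\prod_{j<i}(1-\rho_j)$ have sum $1$. So $R_*$ contains partitions of unity subordinate to any open cover. Fix a finite one $(\alpha_j)$, together with $\beta_j^{pq}\in R_*$ which are the entries of a section on a neighbourhood of $\supp\alpha_j$. Let $P$ be the algebra generated by these functions and by those in (\ref{gens}). It is finitely generated, it separates points, and it satisfies (ii). Writing $\beta_j=\beta_j^{14}$, we have for all small enough $|r|$ and all $x\in X$,
\begin{equation}\label{read}
\sum_j\alpha_j(x)\big(\beta_j(\tau(r)x)-\beta_j(x)\big)=r.
\end{equation}

\subsection{The skew products}

Let $\Omega=X^{\N}$. Its homeomorphisms act on functions by $gf=f\circ g^{-1}$. Let $Q$ be an algebra of functions on $\Omega$ which do not depend on $x_k$. For $w\in G(Q)$, denote by $e_k(w)$ the map which replaces $x_k$ by $w(x)x_k$ and keeps the other components. Put $G_k(Q)=e_k(G(Q))$. If $g$ does not involve the $k$-th factor, then $g\,e_k(w)\,g^{-1}=e_k(gw)$.

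Let $P_j$ be the copy of $P$ in the variable $x_j$. For $I\subset\N$, let $\Gamma_I$ be the group generated by the $G_i(\cO)$ and the $G_i(P_j)$, where $i,j\in I$ and $i\ne j$. Let $R_I$ be the algebra generated by the $\Gamma_I$-translates of the $P_j$, $j\in I$. In particular $R_{\{j\}}$ is a copy of $R_*$. By \S 1.2,
$$G_k(R_I)\subset\Gamma_{I\cup\{k\}}\qquad\text{for }k\notin I.$$
We write $\Gamma=\Gamma_\N$, $R=R_\N$, $R^k=R_{\N\setminus\{k\}}$ and $\Gamma_n=\Gamma_{\{1,\dots,n\}}$. The algebra $R$ is countable.

The group $\Gamma_n$ is a finitely generated group of smooth volume preserving diffeomorphisms of $X^n$. The paths $e_i(E_{pq}(tf))$ show that its elements are isotopic to the identity. It contains $G(\cO)^n$, which is dense in the transitive group $G^n$. Hence it is infinite, and its action is minimal and ergodic.

The next lemma recovers a function by passing it through an auxiliary factor whose position is unknown. This is in the spirit of the register programs of \cite{BC}.

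\begin{lem}\label{transfer}
There is an integer $L$ with the following property. Let $f\in R_I$ and $k\notin I$. Then there is $c\in G_k(\cO[f])$ such that $f\in P_k\vee cP_k$ and such that, for $i\notin I\cup\{k\}$, each $e_i(E_{pq}(f))$ is a product of $L$ elements $[a,[c,a']]$ with $a,a'\in G_i(P_k)$.
\end{lem}

\begin{proof}
Take $c=e_k(\tau(-2^{-l}f))$ with $l$ large, and view $\alpha_j,\beta_j$ as elements of $P_k$. By (\ref{read}), $f=\sum_j2^l\alpha_j\,(c\beta_j-\beta_j)$. Now apply (\ref{stein}), with $a=e_i(E_{pp'}(2^l\alpha_j))$ and $a'=e_i(E_{p'q}(\beta_j))$.
\end{proof}

\subsection{The simplicity of $\Gamma_n$}

We adapt the classical commutator argument (compare \cite{Ep}).

\begin{prop}\label{simple}
The group $\Gamma_n$ is simple for $n\ge3$.
\end{prop}

\begin{proof}
Fix a metric on $X$ and use the maximum metric on $X^n$. Let $K$ be a nontrivial normal subgroup. If $a,a'$ are supported in a set which is disjoint from its image under $g\in K$, then $[a,a']=[[a,g],a']\in K$. By minimality and compactness, there is $r>0$ such that any two elements supported in a common set of diameter at most $r$ commute modulo $K$.

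Choose a positive $\delta\in\cO$ such that $\tau(t)$ moves points by at most $r/10$ for $|t|\le\delta$. Then choose $\varepsilon<r/100$ such that $\tau(\delta)$ moves every point by more than $4\varepsilon$. Let $W_i=G_i(R_{\{1,\dots,n\}\setminus\{i\}})$. Call $e_i(E_{pq}(f))\in W_i$ {\em small} if it moves points by at most $\varepsilon$ and $\supp f\subset X^{n-1}$ has diameter at most $\varepsilon$. Using partitions of unity and division by $2$, we see that small elements generate $W_i$. Recall also that
\begin{equation}\label{supp}
\supp[a,c]\subset\Delta\cup a\Delta\cup c\Delta,\qquad\text{where }\Delta=\supp a\cap\supp c.
\end{equation}

We claim that any $h\in\Gamma_n$ whose support has diameter at most $3\varepsilon$ is central modulo $K$. Let $a\in W_i$ be small, with support meeting that of $h$. Take $\rho\in R_*$ with values in $[0,1]$, equal to $1$ on the $i$-th projection of $\supp h$, and with support of diameter at most $r/10$. Put $c=e_j(\tau(\delta\rho(x_i)))$ for some $j\ne i$. By (\ref{supp}), $h$ and $[a,c]$ are supported in a common set of diameter at most $r$, so they commute modulo $K$. Looking at the $j$-th component, we see that $c^{-1}(\supp h)$ misses $\supp a$. So $h$ commutes with $cac^{-1}$. It therefore commutes with $a$ modulo $K$, which proves the claim.

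For $i\ne j$, the claim applies to the commutator of small elements of $W_i$ and $W_j$, again by (\ref{supp}). So the images of $W_i$ and $W_j$ in $\Gamma_n/K$ commute modulo the centre. Being perfect, they commute. Lemma \ref{transfer} now shows that $K$ contains every $G_i(P_j)$.
\end{proof}

\section{Property (T) for many factors}

\subsection{Passing to infinitely many factors}

Consider an orthogonal representation of $\Gamma\rtimes\fS$ on $H$. For a finite set $I$, let $\fS^I$ be its pointwise stabiliser in $\fS$, and let $H_I$ be the space of vectors fixed by $\fS^I$ and by $\Gamma_{\N\setminus I}$. The representation is {\em tame} if the union of the $H_I$ is dense.

In a tame representation, every vector $v$ fixed by $\fS^I$ belongs to $H_I$. Indeed, given $g\in\Gamma_{\N\setminus I}$, approximate $v$ by a vector of some $H_J$, and use $\fS^I$ to move $J\setminus I$ away from the factors involved in $g$. In particular, a cocycle vanishing on $\fS$ satisfies $b(\Gamma_I)\subset H_I$.

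For $\xi_1\in H_{\{1\}}$, let $\xi_i\in H_{\{i\}}$ be its images under $\fS$. The sum $\partial\xi(g)=\sum_i(1-g)\xi_i$ has finitely many nonzero terms for each $g\in\Gamma\rtimes\fS$, and it defines a cocycle vanishing on $\fS$. Theorem B says that there are no others.

\begin{proof}[Proof of Theorem A from Theorem B]
By \S 2, only property (T) remains to be proved. We follow \cite{Ni,SS}. Choose finite symmetric generating sets $S_e$ of the groups $\Gamma_e$, where $e$ ranges over the pairs in $\N$, in an $\fS$-equivariant way. Suppose that infinitely many $\Gamma_n$ fail to have property (T). By \S 1.1, each of them has a nonzero cocycle $b$ such that the vectors $y_e=\sum_{g\in S_e}b(g)$ have sum zero. We replace $b$ by the direct sum of its conjugates under the permutations of $\{1,\dots,n\}$, so that the products $\langle b(g),b(h)\rangle$ become invariant under these permutations. We then normalise by $\sum_{g\in S_{12}}\|b(g)\|^2=1$. Now
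\begin{equation}\label{count}
\|y_{12}\|^2+2(n-2)\langle y_{12},y_{13}\rangle+\tbinom{n-2}{2}\langle y_{12},y_{34}\rangle=0.
\end{equation}
Since $2y_e=\sum_{g\in S_e}(1-g^{-1})b(g)$, equality (\ref{comm}) gives
$$4\langle y_{12},y_{34}\rangle=\sum_{g\in S_{12},\,h\in S_{34}}\|(1-h)b(g)\|^2\ \ge\ 0.$$
By (\ref{count}), this sum is $O(1/n)$ and $\langle y_{12},y_{13}\rangle\le0$.

Along a subsequence, all the products $\langle b(g),b(h)\rangle$ converge. Their limits define a cocycle of $\Gamma$, still denoted by $b$, whose values span a dense subspace of a Hilbert space $H$. Letting $\sigma b(g)=b(\sigma g\sigma^{-1})$ and $b(\sigma)=0$ for $\sigma\in\fS$, we extend it to $\Gamma\rtimes\fS$. The last displayed sum vanishes in the limit, so $b(S_e)\subset H_e$, and the representation is tame. Since $\langle y_{12},y_{13}\rangle\le0$, the averages of $y_{12},\dots,y_{1l}$ tend to $0$ as $l\to\infty$. All these vectors have the same product with a given vector of $H_{\{1\}}$. Thus $y_{12}$ is orthogonal to $H_{\{1\}}$, and likewise to $H_{\{2\}}$. By Theorem B,
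$$1=\sum_{g\in S_{12}}\langle b(g),(1-g)(\xi_1+\xi_2)\rangle=2\langle y_{12},\xi_1+\xi_2\rangle=0,$$
which is absurd.
\end{proof}

For the rest of \S 3 we fix $b$ as in Theorem B. The sets $I$ and $J$ are finite.

\subsection{The projections attached to subalgebras}

For a subalgebra $Q$ of some $R_I$, let $T_Q$ be the orthogonal projection onto the closure of the space of vectors fixed by $G_k(Q)$ for all large $k$. (Related limit projections are used in \cite{SS}.) We abbreviate $T_f=T_{\cO[f]}$.

\begin{lem}\label{proj}
Let $Q\subset R_I$ and $Q'\subset R_{I'}$, with $I'$ also finite.

\noindent {\rm (i)} $gT_Qg^{-1}=T_{gQ}$ for $g\in\Gamma\rtimes\fS$.

\noindent {\rm (ii)} If $J\cap I=\emptyset$, then $T_Q$ is the identity on $H_J$.

\noindent {\rm (iii)} If $J\supset I$ and $v\in H_J$, then $T_Qv$ lies in $H_J$ and is fixed by $G_k(Q)$ for every $k\notin J$.

\noindent {\rm (iv)} $T_QT_{Q'}=T_{Q\vee Q'}$.
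\end{lem}

\begin{proof}
The first two assertions follow from the definitions. For (iii), note that $T_Q$ commutes with $\fS^J$, so $v'=T_Qv\in H_J$. Hence $\sup_{g\in G_k(Q)}\|gv'-v'\|$ is independent of $k\notin J$. It tends to zero as $k\to\infty$, so it vanishes. For (iv), assertion (i) shows that $T_{Q'}$ commutes with $G_k(Q)$ for large $k$, hence with $T_Q$. Let $J\supset I\cup I'$ and $v\in H_J$. By (iii), $T_QT_{Q'}v$ is fixed by $G_k(Q)$ and $G_k(Q')$ for $k\notin J$, and these groups generate $G_k(Q\vee Q')$. So $T_QT_{Q'}\le T_{Q\vee Q'}$. The opposite inequality is clear.
\end{proof}

\subsection{A first reduction of the cocycle}

\begin{lem}\label{bound}
There is a constant $C$, independent of $b$, such that for $Q\subset R_I$ and $i\notin I$,
$$\sup_{g\in G_i(Q)}\|T_Qb(g)\|\le C\sup_{a\in G_1(P_2)}\|T_{P_2}b(a)\|.$$
\end{lem}

\begin{proof}
The map $T_Qb$ is a cocycle on $G_i(Q)$. By Lemma \ref{unif}, it suffices to treat $g=e_i(E_{pq}(f))$ with $f\in Q$. Take $k\notin I\cup\{i\}$, and take $c$ as in Lemma \ref{transfer}. Let $\hat Q$ be generated by $Q$ and all the $c^jP_k$, $j\in\mathbb Z$. The projection $T=T_{\hat Q}$ commutes with $c$ and with $G_i(P_k)$, so $Tb$ is a cocycle on the group they generate. By Lemma \ref{proj}(iii), $Tb(c)$ is fixed by $G_i(\hat Q)$. Thus, for $a\in G_i(P_k)$,
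$$Tb(cac^{-1})=c\,Tb(a)+(1-cac^{-1})Tb(c)=c\,Tb(a).$$
Since $T\le T_{P_k}$, Lemma \ref{transfer} gives $\|Tb(g)\|\le6L\sup_{a\in G_i(P_k)}\|T_{P_k}b(a)\|$.

It remains to see that $Tb(g)=T_Qb(g)$. By (ii) and (iii) of Lemma \ref{proj}, the vector $T_Qb(g)\in H_{I\cup\{i\}}$ is fixed by $T_{P_k}$ and by $c$, hence by every $T_{c^jP_k}$. By (iii) again, it is fixed by $G_l(\hat Q)$ for all $l\notin I\cup\{i,k\}$. So it is fixed by $T$, as required.
\end{proof}

The right hand side of the lemma is finite, because $G(P)$ is a Kazhdan group. Apply the lemma to $Q=P_2\vee\dots\vee P_l$. We get vectors $\eta^l$ of bounded norm such that $T_Qb(g)=(1-g)\eta^l$ on $G_1(Q)$. By the uniqueness in \S 1.1, we may take $\eta^l$ invariant under the permutations of $\{2,\dots,l\}$. For $a\in G_1(P_2)$ we have $T_Qb(a)=T_{P_2}b(a)$, by Lemma \ref{proj}. So a weak limit point $\eta_1$ of $(\eta^l)$ belongs to $H_{\{1\}}$ and satisfies $T_{P_2}b(a)=(1-a)\eta_1$. Also, $T_{P_2}\eta_1=\eta_1$, and $a$ fixes $T_{P_2}\eta_2$. Therefore $T_{P_2}\,\partial\eta(a)=T_{P_2}b(a)$.

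We replace $b$ by $b-\partial\eta$. By Lemma \ref{bound}, we now have
\begin{equation}\label{red}
T_Qb(g)=0\qquad\text{for all } Q\subset R_I,\ \ k\notin I,\ \ g\in G_k(Q).
\end{equation}

\subsection{The measure associated to the cocycle}

\begin{lem}\label{xi}
For each finitely generated $Q\subset R_I$, there is a unique $\Xi_Q\in\ker T_Q$ such that $b(g)=(1-g)\Xi_Q$ for all $g\in G_k(Q)$ and all large $k$. This vector lies in $H_I$, and the equality holds for every $k\notin I$.
\end{lem}

\begin{proof}
Uniqueness is clear. For $k\notin I$, let $\Pi_k$ be the projection onto the orthogonal complement of the $G_k(Q)$-invariant vectors. These projections commute with each other and with $T_Q$. By property (T), $b(g)=(1-g)v_k$ on $G_k(Q)$ for a unique $v_k\in\Pi_kH$. The $v_k$ are permuted by $\fS^I$ like their indices. By (\ref{red}) we have $T_Qv_k=0$. Averaging (\ref{comm}) over $G_k(Q)$ and $G_l(Q)$ gives $\Pi_lv_k=\Pi_kv_l$.

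Let $v\in H_I$ and $f\in Q$, and take $c\in G_k(Q)$ as in Lemma \ref{transfer}. Since $T_f\ge T_{cP_k}T_{P_k}$ and $T_{P_k}v=v$,
$$\|(1-T_f)v\|\le\|(1-T_{cP_k})v\|\le\|v-cv\|\le2\|\Pi_kv\|.$$
Summing over a finite set of generators of $Q$, we see that $\Pi_k$ is bounded below on $H_I\cap\ker T_Q$. So the image of this space is closed, and some $\Xi$ in it minimises the norm of $d_k=v_k-\Pi_k\Xi$. By symmetry, $\Xi$ does not depend on $k$.

As $d_k=\Pi_k(1-T_Q)d_k$, minimality means that $d_k$ is orthogonal to $H_I$. The product $\langle d_k,d_l\rangle$ is the same for all $l\ne k$, and the weak limit points of $(d_l)$ lie in $H_I$. So this product vanishes. Since $\Pi_ld_k=\Pi_kd_l$, we obtain
$$\|\Pi_ld_k\|^2=\langle\Pi_ld_k,\Pi_kd_l\rangle=\langle d_k,d_l\rangle=0.$$
Thus $d_k=T_Qd_k=0$, and $\Xi_Q=\Xi$ has the required properties.
\end{proof}

Uniqueness and (\ref{red}) give, for $Q\subset Q'$ and $g\in\Gamma\rtimes\fS$,
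\begin{equation}\label{equiv}
\Xi_Q=(1-T_Q)\Xi_{Q'},\qquad \Xi_{gQ}=g\,\Xi_Q+(1-T_{gQ})b(g).
\end{equation}
For the second equality, note that $g\,\Xi_Q+b(g)$ is fixed by the affine action of $G_k(gQ)$ for large $k$.

Let $\cN\subset\{0,1\}^R$ be the compact space of subalgebras of $R$. By Lemma \ref{proj}, the $T_f$ commute, and their joint spectral measure $\cE$ is carried by $\cN$. It is equivariant, and $\cE(\{N:N\supset Q\})=T_Q$ for finitely generated $Q$. By (\ref{equiv}), the finite measures $\|\cE(\cdot)\Xi_Q\|^2$ increase with $Q$. Their supremum is a measure $\nu$ on $\cN$. Writing $A_f=\{N:f\notin N\}$, we claim that:

\smallskip

\noindent (M1) $\nu(A_f)<\infty$ for every $f\in R$;

\noindent (M2) $\nu(A_f\cap A_{f'})=0$ if $f\in R_I$, $f'\in R_J$ and $I\cap J=\emptyset$;

\noindent (M3) $\nu$ is $\fS$-invariant, and for each finitely generated $Q\subset R^k$, its restriction to $\{N\supset Q\}$ is $G_k(Q)$-invariant.

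\smallskip

\noindent Indeed, the first two quantities are $\|\Xi_{\cO[f]}\|^2$ and $\|(1-T_{f'})\Xi_{\cO[f]}\|^2$, and the latter vanishes by Lemma \ref{proj}(ii). For (M3), let $g\in\fS$ and $B\subset\cN$, or let $g\in G_k(Q)$ and $B\subset\{N\supset Q\}$. In both cases $\cE(gB)b(g)=0$, by (\ref{red}) in the second one. So (\ref{equiv}) yields
\begin{equation}\label{move}
\cE(gB)\,\Xi_{gQ'}=g\,\cE(B)\,\Xi_{Q'}
\end{equation}
for every finitely generated $Q'$, and $\nu(gB)=\nu(B)$.

\subsection{The end of the proof}

The following statement will be proved in \S 4.

\begin{prop}\label{key}
If a Borel measure $\nu$ on $\cN$ satisfies {\rm (M1), (M2)} and {\rm (M3)}, then almost every subalgebra which contains all the $P_k$ is equal to $R$.
\end{prop}

Let us deduce Theorem B. Put $A=\{N:N\supset R^1,\ N\not\supset P_1\}$ and $\xi_1=\Xi_{P_1}\in H_{\{1\}}$. By (M2), $\cE(A)\xi_1=\xi_1$. By the proposition, $A$ coincides with $\{N:R^1\subset N\ne R\}$ up to a null set. Any $g\in G_1(P_2)$ preserves the latter set and the measure on it, so $gA=A$ up to a null set. With $Q=P_1\vee gP_1$, equalities (\ref{equiv}) and (\ref{move}) give
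$$g\xi_1=\cE(gA)\Xi_{gP_1}=\cE(gA)\Xi_Q=\cE(A)\Xi_Q=\xi_1.$$
By Lemma \ref{xi}, it follows that $b(g)=(1-g)\xi_2=\partial\xi(g)$. Since $G_1(P_2)$ and $\fS$ generate $\Gamma\rtimes\fS$, we get $b=\partial\xi$. The original cocycle is thus $\partial(\eta+\xi)$. This proves Theorem B, and hence Theorem A, subject to Proposition \ref{key}.

\section{Measures on the space of subalgebras}

We fix $\nu$ as in Proposition \ref{key}. For $N\in\cN$ and $x\in\Omega$, let $N_x$ be the algebra of germs at $x$ of the elements of $N$. For a given function, having its germ in $N_x$ is an open condition on $(N,x)$. Together with compactness and countability, this shows that the sets considered below are Borel.

A map is {\em admissible} for $N$ if it lies in $\fS$ or in some $G_k(N\cap R^k)$. If $g$ is admissible for $N$, then $g^{-1}$ is admissible for $gN$. By (M3), the algebras reached from a null set by successive admissible maps form a null set. Whenever we discard a null set, we also discard these algebras.

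\subsection{Localisation}

\begin{lem}\label{fresh}
Almost every $N$ has the following property. If $Q\subset N$ is finitely generated and $k$ is large enough, then $\psi(w(x)x_k)$ belongs to $N$ for all $\psi\in R_*$ and $w\in G(Q)$.
\end{lem}

\begin{proof}
Fix a finitely generated $Q\subset R_I$, with $I$ finite. The set of $N\supset Q$ for which the conclusion fails for two distinct indices $k,l\notin I$ is a countable union of sets $gg'(\{N\supset Q\}\cap A_f\cap A_{f'})$, with $g\in G_k(Q)$, $g'\in G_l(Q)$, $f\in R_{\{k\}}$ and $f'\in R_{\{l\}}$. These are null by (M2) and (M3).
\end{proof}

A {\em polynomial germ} at $x$ is a polynomial in the entries of local sections at the points $x_k$. Let $\cD$ be the set of those $N$ such that, for every $x\in\Omega$:

\smallskip

\noindent (D1) $N$ contains functions equal to $1$ near $x$ and supported in any given neighbourhood of $x$;

\noindent (D2) $N_x$ contains all polynomial germs.

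\smallskip

\noindent By partitions of unity, a function belongs to $N\in\cD$ as soon as its germ at every $x$ lies in $N_x$. Admissible maps preserve $\cD$, since the composition of a polynomial germ with $e_k(w)$ is a polynomial in polynomial germs and in the entries of $w$.

\begin{lem}\label{inD}
Almost every $N$ which contains all the $P_k$ belongs to $\cD$.
\end{lem}

\begin{proof}
Condition (D2) holds by the choice of $P$. Since $\tau(1)$ has no fixed point, there are a partition of unity $(\rho_j)$ and functions $\psi_j$ in $R_*$ such that $\psi_j$ equals $0$ near $\supp\rho_j$ and $1$ near $\tau(1)\supp\rho_j$. The function $\Phi(r,y)=\sum_j\rho_j(y)\psi_j(\tau(r)y)$ equals $0$ for $r$ near $0$, and $1$ for $r$ near $1$. By Lemma \ref{fresh}, $\Phi(f(x),x_k)$ belongs to $N$ if $f\in N$ and $k$ is large. By the Stone--Weierstrass theorem, $N$ is dense in $C(\Omega)$. Taking $f$ close to a suitable continuous function, we obtain (D1).
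\end{proof}

It now suffices to prove that
\begin{equation}\label{goal}
\text{almost every }N\in\cD\text{ contains all the }R_{\{k\}}.
\end{equation}
Indeed, discard the exceptional set. Then the elements of the groups $G_i(P_j)$ are admissible for every $N\in\cD$. By induction on word length, $gN$ lies in $\cD$ and contains all the $P_k$, for every $g\in\Gamma$. This means that $N=R$.

\subsection{Singular points}

We call $x$ {\em singular} for $N$ if $N_x\ne R_x$.

\begin{lem}\label{one}
For almost every $N\in\cD$, if $x$ is singular for $N$ and $y\ne x$, then $N_y$ contains the germs of all the $R_{\{j\}}$.
\end{lem}

\begin{proof}
Suppose that this fails for $N,x,y$, with $j=1$ say. We may assume that $x_i\ne y_i$ for some $i\ge2$. Otherwise, apply the admissible map $e_k(\tau(h))$, where $h\in N$ equals $1$ near $x$ and $0$ near $y$, and $k$ is large. By (M2), we may also assume that $N\supset R^1$. By Lemma \ref{alg}(iii) and (D2), $F(u)\notin N_y$ for some $F\in\cB$ and some local coordinate $u$ in the first factor. Necessarily $|u(y)|\le5$.

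By countability, we may fix $F$, $u$, a function $f\in R$, and two compact sets $K,K'$ depending on finitely many factors, such that $u$ is defined near $K'$ and some $\rho\in R^1$ equals $0$ near $K$ and $1$ near $K'$. Let $B$ be the set of $N\in\cD$ containing $R^1$ such that $f\notin N_x$ for some $x\in K$, and $F(u)\notin N_y$ for some $y\in K'$. We must show that $\nu(B)=0$.

Let $B_k\subset B$ be the subset where $y$ can be chosen with $y_k\in O$. For large $k$, the set $B$ is $G_k(\cO)$-invariant. Finitely many $G(\cO)$-translates of $O$ cover $X$, so $\nu(B)\le C\nu(B_k)$ with $C$ independent of $k$. Take $h\in R_*$ equal to $s$ on $O$, and put
$$g_k=e_1\big(\tau_u(-\rho\,h(x_k))\big).$$
This map is admissible for each $N\in B$, and it is the identity near $K$. So $\nu(g_kB_k)=\nu(B_k)$ and $g_kB_k\subset A_f\cap\cD$. If $N'\in g_kB_k$, then at some point $y'$ with $y'_k\in O$ we have
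\begin{equation}\label{tilt}
F\big(u'+s(x_k)\big)\notin N'_{y'}\qquad\text{and}\qquad |u'(y')+s(y'_k)|\le5.
\end{equation}
Here $u'$ is given by the same coordinate on $G$ as $u$, and by a lift of $y'_1$ lying in a compact subset of $G$ independent of $k$.

Now fix $N'\in\cD$. By (D2) and compactness, all the germs $u'$ of this kind are germs of finitely many functions $\varphi\in N'$. By (\ref{tube}), the germ in (\ref{tilt}) is that of $\hat F(\tau(\varphi)x_k)$. By Lemma \ref{fresh}, almost every $N'$ therefore lies in only finitely many of the sets $g_kB_k$. Since $\nu(A_f)<\infty$, their measures tend to zero. Hence $\nu(B)=0$.
\end{proof}

We discard the exceptional sets of Lemmas \ref{fresh} and \ref{one}. Let $(N,x)$ be a {\em singular pair}, that is, $N\in\cD$ and $x$ is singular for $N$. Then
\begin{equation}\label{germ}
\text{a function of }R_{\{j\}}\text{ whose germ at }x\text{ lies in }N_x\text{ belongs to }N.
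\end{equation}
Let $u$ be a local coordinate in the $k$-th factor, and let $p$ be a germ at $x$ not involving that factor. The {\em shear} $u\mapsto u+p$ is the germ of $e_k(\tau_u(p))$; at the image point we use the section obtained by multiplying the old lift by $\tau_u(p(x))$. Suppose that $p$ is a polynomial in germs which lie in $N_x$ and come from algebras $R_{\{j\}}$, $j\ne k$. By (\ref{germ}), the shear is then the germ of an admissible map. By Lemma \ref{alg}(ii), this applies to every polynomial germ $p$ not involving $x_k$.

In particular, a local coordinate $u$ in the $j$-th factor can be {\em made standard} in any other factor $k$. First bring $x_k$ into $O$ by an element of $G_k(\cO)$, and let $s$ be the standard coordinate there. Then apply the shears $u\mapsto u-s$ and $s\mapsto s+u$, in this order. These admissible maps change only the factors $j$ and $k$. They carry the germ $u$ to the germ of $s$ at a point of $\tau(u(x))V$.

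\subsection{Two computations of area}

\begin{lem}\label{area}
After discarding a null set, the following holds for every singular pair $(N,x)$ and every local coordinate $u$. If $u(x)=0$, then $\theta(u)\in N_x$. If $u(x)\ne0$, then $1/u\in N_x$.
\end{lem}

\begin{proof}
Let $\cD_1$ be the set of $N\in\cD$ having exactly one singular point $x(N)$. Such an algebra is determined by this point and by its germs there. By Lemma \ref{one}, $\cD_1$ contains each $N\in\cD$ which misses an element of $R_{\{1\}}$.

Let $\Sigma$ be the set of triples $(N,g_1,g_2)$, where $N\in\cD_1$ and $g_j\in\tau(\R)V$ is a lift of $x(N)_j$. Endow it with the measure $\mu$ obtained by integrating the counting measure on the lifts against $\nu$. The lifts define standard coordinates $s,t$ in the first two factors. So each triple determines a point $(s,t)\in\R^2$, and the algebra $\cA$ of those germs of functions of $s,t$ which lie in $N_{x(N)}$.

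The flip $(s,t)\mapsto(t,s)$ and the polynomial shears $(s,t)\mapsto(s+p(t),t)$ lift to bijections of $\Sigma$ which transport $\cA$. Indeed, they are realised by admissible maps $g$, and $gN$ depends only on the germ of $g$ at $x(N)$. Only countably many $g$ are involved, so these bijections preserve $\mu$, by (M3). By (\ref{tube}) and (\ref{germ}), the same holds for $(s,t)\mapsto(s\pm\sqrt t,t)$ on the subset where $1/3<t<4$ and $\sqrt t\in\cA$. For $a\in\cO^\times$, the map $(s,t)\mapsto(as,t/a)$ is a product of flips and linear shears, so it lifts as well.

For $F\in\cB$, let $\Sigma_F=\{|s|<6,\ F(s)\notin\cA\}$. We need two facts.

\smallskip

\noindent (1) The image of $\mu|_{\Sigma_F}$ in the plane is $\lambda\otimes dt$, where $\lambda$ is a finite measure.

\noindent (2) Almost everywhere on $\Sigma_F\cap\{|t|<6\}$, one has $F'(t)\in\cA$ for all $F'\in\cB$.

\smallskip

\noindent To see this, note that $\Sigma_F$ lies over a $G_2(\cO)$-invariant subset of $A_{\hat F(x_1)}$, and that there $N$ determines $g_1$. This subset has finite measure, by (M1). As $G(\cO)$ is dense in $G$, the distribution of $(s,x(N)_2)$ on it is the product of a finite measure and the volume of $X$. The volume lifts to Haar measure on $\tau(\R)V$, which gives (1). Fact (2) follows from (M2) and (\ref{tube}).

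\smallskip

{\em The flat function.} Let $Y=\{s=0,\ \theta(s)\notin\cA\}$. By (1), the distribution of $t$ on $Y$ is $c\,dt$ with $c<\infty$. Since $\theta(s)=\theta(2s)^2$, the lift of $(s,t)\mapsto(2s,t/2)$ sends $Y\cap\{|t|\le1\}$ into $Y\cap\{|t|\le1/2\}$. So $2c\le c$, and $Y$ is null.

\smallskip

{\em The inverse.} Let $Z=\{s\ne0,\ 1/s\notin\cA\}$. The image of $\mu|_Z$ in the plane is invariant under $(s,t)\mapsto(as,t/a)$ for $a$ in the dense subgroup $\pm2^{\mathbb Z}3^{\mathbb Z}$ of $\R^*$. On the strip $1/3<s<4$ it is described by (1). So it has the form $\lambda\otimes dt$, where $|s|^{-1}\lambda$ is a Radon measure on $\R^*$ invariant under this subgroup. It is therefore $c\,ds\,dt$, with $c<\infty$.

Let $D$ be a small disc centred at $(2,1)$. In the part of $\Sigma$ over $D$, consider
$$Z_\pm=\{\sqrt t\in\cA,\ \ 1/(s\pm\sqrt t)\notin\cA\},\qquad Z_0=\{1/(t-s^2)\notin\cA\}.$$
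The area preserving maps $(s\pm\sqrt t,t)$ and $(t-s^2,s)$ carry these sets onto the parts of $Z$ over the respective images of $D$, up to null sets. For $Z_\pm$ this uses (2): the images of $D$ are near $(3,1)$ and $(1,1)$, where $\sqrt t\in\cA$ almost everywhere on $Z$. So each of the three sets has measure $c\,\mathrm{area}(D)$.

The factorisation $s^2-t=(s+\sqrt t)(s-\sqrt t)$ shows that $Z_+\cup Z_-\subset Z_0$. On the other hand, put $s'=s-\sqrt t$ and $t'=t-s'^2/4$. Then $4t'=(2\sqrt t-s')(s+\sqrt t)$, so neither $1/s'$ nor $1/t'$ lies in $\cA$ on $Z_+\cap Z_-$. The map $(s,t)\mapsto(s',t')$ is a product of two shears which lift, and it sends $D$ near $(1,3/4)$. By (2), $Z_+\cap Z_-$ is null. Thus $2c\le c$ once more, and $Z$ is null.

\smallskip

Finally, suppose that the lemma fails for $N,x,u$. If $u(x)\ne0$, multiply $u$ by a unit of $\cO$ so that $1/3<u(x)<4$. After a permutation, make $u$ standard in the first factor, and then bring $x_2$ into $O$. By (\ref{tube}), the resulting algebra misses some $\hat F(x_1)$ at the image of $x$. So it belongs to $\cD_1$, and it lies under a point of $Y$ or $Z$. These algebras form a null set.
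\end{proof}

\subsection{The remaining functions}

Let $(N,x)$ be a singular pair, and let $u$ be a local coordinate. We show that $F(u)\in N_x$ for all $F\in\cB$.

\smallskip

{\em The algebra $N_x$ is closed under exponentiation.} Let $f\in N$. Dividing by a power of $2$, we may assume that $|f|<1$. Take $k$ large, and $\gamma\in G(\cO)$ with $\gamma x_k\in O$. Write $s$ for $s(\gamma x_k)$. By Lemma \ref{fresh}, applied with $w=\tau(f)\gamma$ and $w=\gamma$, and by (\ref{tube}), $N_x$ contains $e^{s+f}$ and $e^{-s}$. So it contains $e^f$. Together with Lemma \ref{area}, this gives $\theta(u)\in N_x$, whatever the value of $u(x)$.

\smallskip

{\em If $u(x)>0$, then $\sqrt u\in N_x$.} Multiplying $u$ by the square of a unit, we may assume that $u(x)$ is as close to $1$ as we wish. Since $u$ and $1/u$ lie in $N_x$, the matrix $\mathrm{diag}(u,1/u,1,1,1,1)$ is the germ of some $w\in G(Q)$, with $Q\subset N$ finitely generated. Take $k$ large, and $\gamma\in G(\cO)$ with $\gamma x_k$ close to $\tau(1)\Lambda$. By Lemma \ref{fresh}, applied with $w\gamma$ and $\gamma$, the algebra $N_x$ contains $\sqrt{us}$, $\sqrt s$ and $1/s$. Their product is $\sqrt u$.

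\smallskip

{\em One has $\kappa(u)\in N_x$.} If $u(x)\ne0$, this follows from the definition of $\kappa$ and the preceding facts. So suppose that $u(x)=0$.

We first claim that $\theta(u/t)\in N_x$ for every local coordinate $t$ in another factor with $t(x)>0$. Multiplying $u$ and $t$ by the same unit, we may assume that $1/3<t(x)<4$. Make $t$ standard without touching the factor of $u$. Then $1/t$ is the germ of a function $\hat F$, and it lies in $N_x$. Let $v$ be a local coordinate in a further factor. The map $(u,v)\mapsto(u/t,tv)$ is a product of shears with coefficients in $\cO[t,1/t]$, and these are germs of admissible maps by (\ref{germ}). It turns $u/t$ into a local coordinate vanishing at the singular point. Lemma \ref{area} now proves the claim.

Next, let $h\in N$ have germ $\theta(1-u)$ at $x$, so that $h(x)=1/e$. Take $k$ large, so that $h\in R^k$, and a local coordinate $t$ in the $k$-th factor with $0<t(x)<1/e$. Near $x$,
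$$\kappa(u)=\theta(u/h)=\theta(u/t)\,\theta\big(u/(h-t)\big).$$
The first factor lies in $N_x$ by the claim. So does the second one, because the admissible map $e_k(\tau_t(-h))$ turns $h-t$ into a local coordinate and leaves $u$ unchanged.

\smallskip

Each function of $\cB$ is locally a product of functions treated above, so $F(u)\in N_x$ for all $F\in\cB$. By Lemma \ref{alg}(iii), $N_x$ contains the germs of all the $R_{\{k\}}$ when $x$ is singular. At the other points this is automatic. This establishes (\ref{goal}), and the proof of Proposition \ref{key} is complete.

\end{document}
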